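\documentclass{amsproc}
\usepackage{amssymb,amsmath}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{problem}{Question}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\DS}{\mathcal{D}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\hol}{\operatorname{hol}}

\begin{document}
\title[Mostow rigidity relative to the holonomy]{Deformation of Hyperbolic Cone-Structures: Mostow rigidity relative to the holonomy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a closed hyperbolic cone-manifold of dimension $n\geq3$, singular along a totally geodesic submanifold of codimension two, is determined up to isometry by the fundamental group of its regular part and its holonomy representation. The cone angles are arbitrary and are not part of the data, and no homeomorphism is assumed. In dimension $3$ the result extends to cusps and to singularities of Dehn surgery type. Hence Thurston's space of Dehn surgery structures is an open subset of the character variety, which answers a question of Yoshida. We also prove that a geodesic branched covering of a closed hyperbolic manifold is determined, together with its branch locus, by its homotopy class. The proof is a maximum principle on the sphere at infinity, and the rigidity fails in dimension $2$. We give applications to degenerations of cone structures and to small links.
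\end{abstract}
\maketitle

\section{Introduction}

Let $M$ be a closed connected manifold of dimension $n$ and let $\Sigma\subset M$ be a closed submanifold of codimension two. A \emph{hyperbolic cone structure} with topological type $(M,\Sigma)$ is a length metric on $M$ which is hyperbolic on $N=M-\Sigma$ and has the local form
\[
dr^{2}+\sinh^{2}r\,d\theta^{2}+\cosh^{2}r\,g_{\HH^{n-2}},\qquad\theta\in\mathbb{R}/\alpha\mathbb{Z},
\]
along $\Sigma=\{r=0\}$. The \emph{cone angle} $\alpha$ is constant on each component of $\Sigma$. In this paper it may be any positive number, including $2\pi$. Such a structure has a developing map $\widetilde{N}\to\HH^{n}$ and a holonomy representation $\rho:\pi_{1}N\to\operatorname{Isom}(\HH^{n})$, which is in general neither discrete nor faithful.

For $n=3$ these structures can be deformed. Thurston asked whether the metric of a closed hyperbolic $3$-manifold can be joined to the complete metric on the complement of a simple closed geodesic by decreasing a cone angle from $2\pi$ to $0$. With this question in view, Barreto \cite{Bar1,Bar2} studied the limits of sequences of cone structures whose singular length is bounded, a condition which holds when the holonomies converge.

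Deformations are usually constructed in the character variety, while degenerations are described in terms of metrics. Near a given structure the two points of view agree \cite{Thu}. The global comparison is the following problem.

\begin{problem}\label{q}
Is a hyperbolic cone structure determined by its holonomy?
\end{problem}

For surfaces the answer is negative. A power of a Dehn twist around two cone points can fix the holonomy and move the structure \cite{Mon}, and cone points of angle $4\pi$ can be displaced without changing the holonomy \cite{Tan}.

In dimension $3$, Kojima \cite{Koj} proved that cone angles not exceeding $\pi$ determine the structure. He deforms it to the complete one, using the local rigidity theorem of Hodgson and Kerckhoff \cite{HK1}. Beyond $\pi$ the singular locus can collide with itself as the angles decrease \cite{Yos1}, and beyond $2\pi$ even infinitesimal rigidity fails \cite{Izm}. One cannot rely on positive spun triangulations either, since they need not exist \cite{FPS}. For singularities of Dehn surgery type, Dowty \cite{Dow} constructed invariants of the holonomy which, away from a subvariety, are local parameters and distinguish the Dehn fillings.

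The closest earlier result is due to Yoshida \cite[Theorem 4.1]{Yos2}. It states that a cone structure on a given three-dimensional pair $(M,\Sigma)$ is determined by its holonomy \emph{together with its cone angles}. The holonomy of a meridian records the angle only modulo $2\pi$, and Yoshida asks whether two cone structures with different angles can have the same holonomy \cite[Question 4.5]{Yos2}.

Our principal result answers Question \ref{q} in the form taken by Mostow's theorem.

\begin{theorem}\label{main}
Let $(M,\Sigma)$ and $(M',\Sigma')$ be closed hyperbolic cone-manifolds of dimension $n\geq3$, with arbitrary cone angles and with holonomies $\rho$ and $\rho'$. Let
\[
\vartheta:\pi_{1}(M-\Sigma)\to\pi_{1}(M'-\Sigma')
\]
be an isomorphism such that $\rho'\circ\vartheta$ is conjugate to $\rho$. Then $\vartheta$ is induced by an isometry $(M,\Sigma)\to(M',\Sigma')$. In particular the two structures have the same cone angles.
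\end{theorem}

In dimension $3$ the natural setting is larger. Let $N$ be the interior of a compact orientable $3$-manifold whose boundary is a nonempty union of tori. Denote by $\DS(N)$ the space of isotopy classes of hyperbolic structures on $N$ each of whose ends is a cusp or a singularity of Dehn surgery type (see Section \ref{dehn}). It contains the cone structures on all the Dehn fillings of $N$ that are singular along the cores. Denote by $X(N)$ the variety of $PSL_{2}(\mathbb{C})$-characters of $\pi_{1}N$.

\begin{theorem}\label{embedding}
The holonomy map $\hol:\DS(N)\to X(N)$ is injective. It is a homeomorphism onto an open subset of $X(N)$.
\end{theorem}

Thus the generalized Dehn surgery coefficients are functions of the character, and the phenomenon in Yoshida's question does not occur.

When all the cone angles belong to $\{4\pi,6\pi,\ldots\}$, we call $M$ a \emph{branched hyperbolic manifold}. The holonomy is then defined on $\pi_{1}M$, a group which does not refer to $\Sigma$. It still determines $\Sigma$.

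\begin{theorem}\label{branched}
Let $M$ and $M'$ be closed branched hyperbolic manifolds of dimension $n\geq3$. Every isomorphism $\pi_{1}M\to\pi_{1}M'$ which conjugates their holonomies is induced by an isometry.
\end{theorem}

A branched covering of a closed hyperbolic manifold is \emph{geodesic} if the pulled-back metric is a cone structure in the above sense. The coverings of Gromov and Thurston \cite{GT} are examples.

\begin{corollary}\label{covers}
Let $F:M\to M_{0}$ and $F':M'\to M_{0}$ be geodesic branched coverings of a closed hyperbolic manifold of dimension $n\geq3$. Every homotopy equivalence $h:M\to M'$ with $F'\circ h\simeq F$ is homotopic to a homeomorphism $\Psi$ with $F'\circ\Psi=F$.
\end{corollary}

Returning to sequences of cone structures, we find that their degeneration can be read in the character variety.

\begin{corollary}\label{sequences}
Let $M_{i}$ be hyperbolic cone structures with topological type $(M,\Sigma)$, where $M$ is a closed orientable $3$-manifold. If their characters converge to the character of some $g\in\DS(M-\Sigma)$, then $M_{i}$ converges to $g$, and the cone angles and the singular lengths converge. In particular, if the characters converge to that of the complete structure, then the cone angles and the singular lengths tend to zero.
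\end{corollary}

For small links (see Section \ref{small}) we obtain a uniform bound, valid also in the range of angles where no local rigidity theorem is available.

\begin{corollary}\label{finite}
Let $\Sigma$ be a small link with $l$ components in a closed orientable $3$-manifold $M$. There is a constant $C=C(M,\Sigma)$ such that, for every $\alpha\in(0,\infty)^{l}$, there are at most $C$ isotopy classes of hyperbolic cone structures with topological type $(M,\Sigma)$ and cone angles $\alpha$.
\end{corollary}

\begin{remark}
We do not prove that cone angles at most $2\pi$ determine the structure, and we do not decide Thurston's question. Theorem \ref{embedding} reduces both to questions about the subset $\hol(\DS(N))$ of the character variety.
\end{remark}

The proof does not deform the structures. We consider the components of the preimage of a horoball under the developing map. As the horoball grows, components merge only when it becomes tangent to the image of a singular axis, and they merge along a tree. Given two structures with the same holonomy, the levels at which corresponding components merge differ by a bounded amount. A maximum principle in the centre of the horoball shows that they are equal, and the metric can be recovered from these levels.

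The completed universal cover on which we work is the ramification of Panov and Petrunin \cite{PP}. The comparison of merge levels is modelled on the interleaving of merge trees in persistence theory \cite{MBW}.

\section{Metric Geometry}

From now on $n\geq3$, and $S_{\infty}$ is the sphere at infinity of $\HH^{n}$. For $\xi\in S_{\infty}$, let $b_{\xi}$ be the Busemann function which vanishes at a fixed origin and tends to $-\infty$ towards $\xi$. A \emph{subspace} is a complete totally geodesic submanifold of $\HH^{n}$ of codimension two. For a subspace $P$ we write $b_{\xi}(P)=\inf_{P}b_{\xi}$. If $\xi\notin\partial P$, the infimum is attained exactly at the foot of the perpendicular from $\xi$, and it is continuous in $\xi$.

The next lemma is the only point of the proof of Theorem \ref{rigid} where the dimension matters.

\begin{lemma}\label{nomax}
Let $P$ and $Q$ be subspaces. If $\xi\mapsto b_{\xi}(Q)-b_{\xi}(P)$ has a local maximum at a point $\xi_{0}\notin\partial P\cup\partial Q$, then $P=Q$.
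\end{lemma}

\begin{proof}
Use the upper half-space model with $\xi_{0}=\infty$. Then $P$ is a hemisphere
\[
P=\{(x,h)\;;\;|x-z_{P}|^{2}+h^{2}=r_{P}^{2},\ \langle x-z_{P},w_{P}\rangle=0\},
\]
where $z_{P},w_{P}\in\mathbb{R}^{n-1}$ and $|w_{P}|=1$. Up to a factor depending only on $\xi\in\mathbb{R}^{n-1}$, we have $e^{b_{\xi}(x,h)}=(|x-\xi|^{2}+h^{2})/h$. Minimizing over $P$ gives, up to such a factor,
\[
e^{2b_{\xi}(P)}=r_{P}^{-2}\left[(|\xi-z_{P}|^{2}-r_{P}^{2})^{2}+4r_{P}^{2}\langle\xi-z_{P},w_{P}\rangle^{2}\right].
\]
In the chart $\eta=\xi/|\xi|^{2}$ at $\xi_{0}$, the bracket divided by $|\xi|^{4}$ equals $1-4\langle\eta,z_{P}\rangle+O(|\eta|^{2})$. The vanishing of the first derivative therefore gives $z_{P}=z_{Q}$. After a translation both are zero, and the same quotient becomes
\[
1+2r_{P}^{2}\left(2\langle\eta,w_{P}\rangle^{2}-|\eta|^{2}\right)+O(|\eta|^{4}).
\]
At a local maximum we thus have, for every unit vector $\eta$,
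\[
r_{Q}^{2}\left(2\langle\eta,w_{Q}\rangle^{2}-1\right)\leq r_{P}^{2}\left(2\langle\eta,w_{P}\rangle^{2}-1\right).
\]
Since $n\geq3$, we can take $\eta\perp w_{P}$, which gives $r_{P}\leq r_{Q}$. Taking $\eta=w_{Q}$ then gives $r_{Q}=r_{P}$ and $w_{Q}=\pm w_{P}$.
\end{proof}

\begin{definition}
A \emph{ramified space} is a simply connected complete length space $Y$, together with a map $D:Y\to\HH^{n}$, a number $a>0$ and a family of closed subsets called \emph{axes}, such that:
\begin{enumerate}
\item[$i.$] off the axes, $Y$ is a hyperbolic manifold and $D$ is a local isometry;
\item[$ii.$] the open tubes $T_{p}=B_{Y}(p,a)$ about the axes $p$ are pairwise disjoint;
\item[$iii.$] $D$ maps each axis $p$ isometrically onto a subspace, and $D|_{T_{p}}$ is the cyclic covering of $B_{\HH^{n}}(D(p),a)$ branched along $D(p)$, of some degree $k_{p}\in\{2,3,\ldots,\infty\}$, with the pulled-back length metric.
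\end{enumerate}
\end{definition}

The map $D$ preserves the lengths of curves. By completeness, a geodesic of $\HH^{n}$ can be lifted from any point above its origin, uniquely as long as the lift avoids the axes. We may decrease $a$ at will, and we always set $s=a/4$.

Let $E_{p}$ be the unit normal bundle of an axis $p$, so that $T_{p}$ consists of the points $\exp(te)$ with $e\in E_{p}$ and $0\leq t<a$. For $e\in E_{p}$, let $\xi(e)\in S_{\infty}$ be the endpoint of the ray of $\HH^{n}$ determined by $e$, and put
\[
\beta(e)=b_{\xi(e)}(D(p)).
\]
The map $\xi:E_{p}\to S_{\infty}-\partial D(p)$ is a connected cyclic covering of degree $k_{p}$. We denote by $\nu$ the rotation by $2\pi$, which generates its deck group.

A \emph{level function} is either some $b_{\xi}$, whose \emph{centre} is $\xi$, or the distance to a point $o\in\HH^{n}$, whose centre is $o$. In the second case we only consider levels $c>0$. Given a level function $f$, we abbreviate $f(y)=f(D(y))$ and $f(p)=\inf_{p}f$, and we set
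\[
K(f,c)=\{y\in Y\;;\;f(y)<c\}.
\]
This is the preimage of an open horoball or ball. The \emph{merge level} of $x,y\in Y$ is
\[
m_{f}(x,y)=\inf\{c\;;\;x\text{ and }y\text{ lie in one component of }K(f,c)\}.
\]
We write $K(\xi,c)$, $m_{\xi}$ and $m_{o}$ according to the centre. For a second ramified space $Y'$, all the corresponding objects carry a prime.

\begin{definition}
A group $\Gamma$ \emph{acts on $Y$ with holonomy $\rho$} if it acts by isometries, $D\circ\gamma=\rho(\gamma)\circ D$ for every $\gamma\in\Gamma$, and the stabilizer of each axis $p$ acts cocompactly on $E_{p}$. We denote by $\Gamma_{p}$ the subgroup of this stabilizer, of index at most two, which commutes with $\nu$.
\end{definition}

\begin{definition}\label{coarse}
Two actions of $\Gamma$ on ramified spaces $Y$ and $Y'$, with the same holonomy, are \emph{coarsely equivalent} if there are a $\Gamma$-set $I$, equivariant maps $i\mapsto x_{i}\in Y$ and $i\mapsto x'_{i}\in Y'$, and a constant $L$ such that the following conditions hold, as well as those obtained by exchanging $Y$ and $Y'$:
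\begin{enumerate}
\item[$i.$] $d(D(x_{i}),D'(x'_{i}))\leq L$ for every $i\in I$;
\item[$ii.$] each component of each $K(\xi,c)$ contains points $x_{i}$ with $b_{\xi}(x_{i})$ arbitrarily negative;
\item[$iii.$] if $x_{i}$ and $x_{j}$ lie in one component of $K(\xi,c)$, then $x'_{i}$ and $x'_{j}$ lie in one component of $K'(\xi,c+L)$.
\end{enumerate}
\end{definition}

\section{Ramified spaces with the same holonomy}

All the results of the introduction will be deduced from the following statement.

\begin{theorem}\label{rigid}
Suppose that $\Gamma$ acts on two ramified spaces $Y$ and $Y'$ with the same holonomy, and that the actions are coarsely equivalent. Then there is a $\Gamma$-equivariant isometry $\Psi:Y\to Y'$ such that $D'\circ\Psi=D$.
\end{theorem}

The first part of this section studies merge levels, and the second part proves the theorem.

\subsection{Preliminary results}

Let $f$ be a level function and $p$ an axis. The set $\{f<c\}\cap D(T_{p})$ is convex. If $f(p)<c$, then $K(f,c)\cap T_{p}$ is star-shaped about a point of $p$, hence contractible.

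If $c\leq f(p)<c+s$, the convex set is nonempty and disjoint from $D(p)$. Then $K(f,c)\cap T_{p}$ is the disjoint union of $k_{p}$ homeomorphic copies of it, which we call the \emph{sheets} of $p$. They correspond bijectively to the normal vectors $e$ at the lowest point of $p$ which point to the centre of $f$. The sheet of $e$ contains $\exp(te)$ for some $t<s$. When $f=b_{\xi}$, it also contains $\exp(2se)$.

Let $\G(f,c)$ be the following bipartite graph. Its vertices are the components of $K(f,c)$ and the axes $p$ with $c\leq f(p)<c+s$. Each sheet of $p$ defines an edge, joining $p$ to the component which contains that sheet.

\begin{lemma}\label{forest}
The graph $\G(f,c)$ is a forest; in particular it has no multiple edges. If $c<c_{1}\leq c+s$, two points of $K(f,c)$ lie in one component of $K(f,c_{1})$ if and only if their components are joined in $\G(f,c)$ by a path all of whose axes satisfy $f(p)<c_{1}$.
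\end{lemma}

\begin{proof}
Write $K=K(f,c)$ and $K_{1}=K(f,c_{1})$. Let $\mathcal{P}$ be the set of axes with $f(p)<c_{1}$, let $T$ be the union of their tubes, and put $Z=K\cup T$. Let $\G_{1}$ be the subgraph of $\G(f,c)$ obtained by deleting the axes outside $\mathcal{P}$.

All the components of $T$ and of $K\cap T$ are contractible. The Mayer--Vietoris sequence gives an exact sequence
\[
0\to H_{1}(K)\to H_{1}(Z)\to H_{0}(K\cap T)\to H_{0}(K)\oplus H_{0}(T)\to H_{0}(Z)\to0 .
\]
The map out of $H_{0}(K\cap T)$ is the boundary map of the graph formed by $\G_{1}$ and one extra leaf for each axis with $f(p)<c$. Therefore:
\begin{enumerate}
\item[(a)] $H_{1}(K)\to H_{1}(Z)$ is injective;
\item[(b)] the components of $Z$ correspond to those of $\G_{1}$;
\item[(c)] a loop of $Z$ which follows a nontrivial cycle of $\G_{1}$ is nonzero in $H_{1}(Z)$.
\end{enumerate}

We now construct a map $\Phi:K_{1}\to Z$. Let $\delta(y)\in[0,\infty]$ be the distance from $y$ to the union of the axes of $\mathcal{P}$. Choose a continuous function $\chi:[0,\infty]\to[0,1]$ equal to $0$ on $[0,s]$ and to $1$ on $[2s,\infty]$. Define $\Phi(y)$ by moving $y$ a distance $s\chi(\delta(y))$ along the lift of the geodesic from $D(y)$ to the centre of $f$, stopping if the centre is reached.

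If $y$ moves at all, then $\delta(y)>s$. The lifted segment stays in $K_{1}$, so the only axes it could meet are those of $\mathcal{P}$, and it is too short to reach them. Hence $\Phi$ is well defined and continuous. If $\delta(y)\geq2s$ then $\Phi(y)\in K$, and otherwise $\Phi(y)\in T$ because $3s<a$. On the set
\[
K^{+}=K\cup\{y\in K_{1}\;;\;\delta(y)\leq s\}
\]
the map $\Phi$ is homotopic in $Z$ to the inclusion: the motion preserves $K$ and fixes the second set.

Every path of $\G_{1}$ is followed by a path in $K^{+}\subset K_{1}$, because two sheets of $p$ are joined through the lowest point of $p$ by two segments of length less than $s$. Conversely, if two points of $K$ are joined in $K_{1}$, we apply $\Phi$ and (b). This proves the second assertion.

Now take $c_{1}=c+s$. By (a) and the existence of $\Phi$, the map $H_{1}(K(f,c))\to H_{1}(K(f,c+s))$ is injective, for every $c$. The simply connected space $Y$ is the increasing union of the open sets $K(f,c+js)$, $j\in\mathbb{N}$. Hence $H_{1}(K(f,c))=0$ for every $c$. A cycle of $\G(f,c)$ is followed by a loop in $K^{+}$. This loop bounds in $K_{1}$, so it bounds in $Z$ by means of $\Phi$. By (c) the cycle is trivial.
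\end{proof}

We will use a concrete description of the reduced paths of $\G(f,c)$. A \emph{walk at level $c$} from $x$ to $y$ consists of paths $\sigma_{0},\ldots,\sigma_{k}$ in $K(f,c)$ and of axes $q_{1},\ldots,q_{k}$ of $\G(f,c)$ such that:
\begin{itemize}
\item $\sigma_{0}$ starts at $x$, $\sigma_{k}$ ends at $y$, and $q_{j}\neq q_{j+1}$ for all $j$;
\item the end of $\sigma_{j-1}$ and the origin of $\sigma_{j}$ are distinct points of $T_{q_{j}}$ with the same image under $D$.
\end{itemize}
These two points lie in different sheets. A walk therefore defines a reduced path of $\G(f,c)$, and every reduced path between components comes from a walk. By Lemma \ref{forest}, the axes of a walk are pairwise distinct and depend only on $f$, $c$, $x$ and $y$. Moreover, if $k\geq1$,
\begin{equation}\label{walk}
m_{f}(x,y)=\max_{j}f(q_{j}).
\end{equation}

Suppose that $m=m_{f}(x,y)>\max(f(x),f(y))$. Since paths are compact, $x$ and $y$ lie in different components of $K(f,m)$. By Lemma \ref{forest} they are joined by a walk at level $m$, and by \eqref{walk} all its axes have level exactly $m$. We call the sequence of these axes the \emph{chain} from $x$ to $y$.

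\begin{lemma}\label{merge}
Let $x,y\in Y$.
\begin{enumerate}
\item[$i.$] Suppose that $m_{\xi_{0}}(x,y)>\max(b_{\xi_{0}}(x),b_{\xi_{0}}(y))$, with chain $q_{1},\ldots,q_{k}$. For $\xi$ near $\xi_{0}$ we have $m_{\xi}(x,y)=\max_{j}b_{\xi}(q_{j})$. If these $k$ numbers are equal, the chain for $\xi$ is again $q_{1},\ldots,q_{k}$.
\item[$ii.$] The function $\xi\mapsto m_{\xi}(x,y)$ is continuous.
\item[$iii.$] For every $o\in\HH^{n}$ we have $m_{o}(x,y)=\max_{\xi}\left(m_{\xi}(x,y)-b_{\xi}(o)\right)$.
\item[$iv.$] Let $p$ and $q$ be axes with $D(p)=D(q)=P$. Suppose that, for all $\xi\notin\partial P$ and all $c>b_{\xi}(P)$, they meet a common component of $K(\xi,c)$. Then $p=q$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Put $m=m_{\xi_{0}}(x,y)$. The paths of a walk at level $m$ are compact, so they lie in $K(\xi_{0},c)$ for some $c\in(m-s,m)$. For $\xi$ near $\xi_{0}$ they still lie in $K(\xi,c)$, and $c<b_{\xi}(q_{j})<c+s$. They thus form a walk at level $c$ for $b_{\xi}$, and \eqref{walk} applies. If the numbers $b_{\xi}(q_{j})$ are equal, the same paths form a walk at their common level.

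(ii) Upper semicontinuity follows from the compactness of paths. Lower semicontinuity follows from (i) at the points where (i) applies, and from $m_{\xi}(x,y)\geq\max(b_{\xi}(x),b_{\xi}(y))$ at the others.

(iii) The ball $B(o,t)$ lies in the horoball $\{b_{\xi}<b_{\xi}(o)+t\}$, so $m_{\xi}-b_{\xi}(o)\leq m_{o}$ for all $\xi$. Put $m=m_{o}(x,y)$. If $m$ is the distance from $o$ to $D(x)$ or to $D(y)$, equality holds for a point $\xi$ in the opposite direction from $o$.

Otherwise take a walk at level $m$ from $x$ to $y$, with axes $q_{1},\ldots,q_{k}$. Let $z\in\partial B(o,m)$ be the image of the lowest point of $q_{1}$. Let $\xi$ be the endpoint of the ray from $z$ through $o$, and put $c=b_{\xi}(o)+m$. The horoball $\{b_{\xi}<c\}$ contains the whole closed ball except $z$.

If the lowest point of $q_{j}$ does not lie above $z$, then $b_{\xi}(q_{j})<c$, so $\sigma_{j-1}$ and $\sigma_{j}$ can be joined inside $K(\xi,c)\cap T_{q_{j}}$. If it lies above $z$, then $b_{\xi}(q_{j})=c$. Since the $q_{j}$ are pairwise distinct, we obtain a walk at level $c$ for $b_{\xi}$ which contains $q_{1}$. By \eqref{walk}, $m_{\xi}(x,y)=c$.

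(iv) Choose $x\in p$ and $y\in q$ above the same point $o$. The function $b_{\xi}$ is convex on $P$, so the hypothesis gives $m_{\xi}(x,y)=b_{\xi}(o)$ for $\xi\notin\partial P$. By (ii) and (iii), $m_{o}(x,y)=0$. But the component of $x$ in $D^{-1}(B(o,s))$ is contained in $T_{p}$. Hence $y\in T_{p}$ and $q=p$.
\end{proof}

We come to the maximum principle. Let $\Gamma$ act on $Y$ and $Y'$ with the same holonomy, and let $p$ be an axis of $Y$.

\begin{definition}
A \emph{family of height $\kappa\in\mathbb{R}$ over $p$ in $Y'$} assigns to each $e\in E_{p}$ a component $A_{e}$ of $K'(\xi(e),\beta(e)+\kappa)$, in such a way that $A_{\gamma e}=\gamma A_{e}$ for $\gamma\in\Gamma_{p}$, and that each point of $A_{e_{0}}$ belongs to $A_{e}$ for all $e$ close enough to $e_{0}$.
\end{definition}

\begin{lemma}\label{principle}
Let $A$ and $B$ be families of height $\kappa$ over $p$ in $Y'$. Then one of the following statements holds:
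\begin{enumerate}
\item[$i.$] $A_{e}=B_{e}$ for every $e\in E_{p}$;
\item[$ii.$] there is an axis $p'$ of $Y'$ with $D'(p')=D(p)$ such that, for every $e\in E_{p}$, the points of $A_{e}$ merge with those of $B_{e}$ at level $\beta(e)\geq\beta(e)+\kappa$, and the chain between them consists of $p'$ alone.
\end{enumerate}
\end{lemma}

\begin{proof}
The set $\Delta=\{e\;;\;A_{e}\neq B_{e}\}$ is closed and $\Gamma_{p}$-invariant. Suppose that it is not empty. For $e\in\Delta$ put
\[
u(e)=m'_{\xi(e)}(x,y)-\beta(e),\qquad x\in A_{e},\ y\in B_{e}.
\]
This number is at least $\kappa$, and neither it nor the chain from $x$ to $y$ depends on the choice of $x$ and $y$. The function $u$ is $\Gamma_{p}$-invariant, and it is continuous by Lemma \ref{merge}(ii). By cocompactness it attains its maximum.

Let $e_{0}$ be any point of maximum. Fix $x\in A_{e_{0}}$ and $y\in B_{e_{0}}$, and let $q_{1},\ldots,q_{k}$ be their chain. For $e$ near $e_{0}$ we have $x\in A_{e}$ and $y\in B_{e}$, and Lemma \ref{merge}(i) gives
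\begin{equation}\label{local}
m'_{\xi(e)}(x,y)-\beta(e)=\max_{j}\left(b_{\xi(e)}(q_{j})-b_{\xi(e)}(p)\right).
\end{equation}
The left side is at most $u(e_{0})$ if $e\in\Delta$, and it is less than $\kappa\leq u(e_{0})$ if $e\notin\Delta$. Each of the $k$ functions on the right equals $u(e_{0})$ at $e_{0}$, so each has a local maximum there. As $\xi$ is a local homeomorphism, Lemma \ref{nomax} gives $D'(q_{j})=D(p)$ for all $j$.

It follows that $u(e_{0})=0$, that $\kappa\leq0$, and that \eqref{local} vanishes near $e_{0}$. So every $e$ near $e_{0}$ belongs to $\Delta$ and is a point of maximum, with the same chain by Lemma \ref{merge}(i). The set of points of maximum is therefore open and closed in the connected space $E_{p}$. It is all of $E_{p}$, and the chain is constant.

If $k\geq2$, the distinct axes $q_{1}$ and $q_{2}$ would satisfy the hypothesis of Lemma \ref{merge}(iv). Hence $k=1$.
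\end{proof}

\subsection{Proof of Theorem \ref{rigid}}

We use the same number $a$ for both spaces. If neither has an axis, then $D$ and $D'$ are isometries and there is nothing to prove, so we exclude this case.

For an axis $p$ of $Y$ and $e\in E_{p}$, let $S_{e}$ be the component of $K(\xi(e),\beta(e)-s)$ which contains $\exp(2se)$. By compactness of paths, $e\mapsto S_{e}$ is a family of height $-s$ over $p$ in $Y$. Since $\G(\xi(e),\beta(e))$ has no multiple edges,
\begin{equation}\label{distinct}
S_{e}\neq S_{\bar e}\quad\text{whenever }e\neq\bar e\in E_{p}\text{ and }\xi(e)=\xi(\bar e).
\end{equation}

\medskip\noindent\textbf{Step 1: the components of the preimages of horoballs correspond.}
For $R\geq0$, consider the following property.

\begin{quote}
$(P_{R})$ There is $\Lambda\geq0$ such that, for all $\xi$ and $c$, if $x_{i}$ and $x_{j}$ lie in one component of $K(\xi,c)$ and have levels less than $c-\Lambda$, then $x'_{i}$ and $x'_{j}$ lie in one component of $K'(\xi,c+R)$.
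\end{quote}

Property $(P_{L})$ holds by Definition \ref{coarse}. Assume $(P_{R})$. To a component $U$ of $K(\xi,c)$ we associate the component $\iota_{R}(U)$ of $K'(\xi,c+R)$ which contains $x'_{i}$ for all $x_{i}\in U$ of level less than $c-\Lambda$. The map $\iota_{R}$ is equivariant and respects inclusions as $c$ increases.

Moreover $e\mapsto\iota_{R}(S_{e})$ is a family of height $R-s$ over $p$ in $Y'$. Indeed, choose $x_{i}\in S_{e_{0}}$ of level less than $\beta(e_{0})-s-\Lambda$. Both conditions persist for $e$ near $e_{0}$, so $x'_{i}\in\iota_{R}(S_{e})$ for such $e$. Any other point of $\iota_{R}(S_{e_{0}})$ is joined to $x'_{i}$ by a compact path in that open set.

\medskip\noindent\textbf{Claim.} \emph{$(P_{R})$ implies $(P_{R_{1}})$, where $R_{1}=\max(R-s,0)$.}

\medskip\noindent\textbf{Proof of the claim.}
Apply Lemma \ref{principle} to the families $\iota_{R}(S_{e})$ and $\iota_{R}(S_{\nu e})$. In either alternative, these two sets lie in one component of $K'(\xi(e),t)$ for every $t>\beta(e)+R_{1}$. By iteration the same is true of $\iota_{R}(S_{e})$ and $\iota_{R}(S_{\bar e})$, for any $\bar e\in E_{p}$ with $\xi(\bar e)=\xi(e)$.

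Let $x_{i}$ and $x_{j}$ lie in one component of $K(\xi,c)$, with levels less than $c-s-\Lambda$. By Lemma \ref{forest} there is a path
\[
U_{0},\ p_{1},\ U_{1},\ \ldots,\ p_{k},\ U_{k}
\]
in $\G(\xi,c-s)$ with $x_{i}\in U_{0}$ and $x_{j}\in U_{k}$. Let $e$ and $\bar e$ be the vectors of the two sheets of $p_{l}$ used by this path. Since $\beta(e)<c$, we have $S_{e}\subset U_{l-1}$ and $S_{\bar e}\subset U_{l}$. Hence $\iota_{R}(U_{l-1})$ and $\iota_{R}(U_{l})$ contain $\iota_{R}(S_{e})$ and $\iota_{R}(S_{\bar e})$ respectively.

The sets $\iota_{R}(U_{l-1})$ and $\iota_{R}(U_{l})$ are connected subsets of $K'(\xi,c-s+R)\subset K'(\xi,c+R_{1})$. By the first paragraph, with $t=c+R_{1}$, they lie in one component of $K'(\xi,c+R_{1})$. Since $x'_{i}\in\iota_{R}(U_{0})$ and $x'_{j}\in\iota_{R}(U_{k})$, we obtain $(P_{R_{1}})$ with the constant $\Lambda+s$.\hfill$\diamond$

\medskip
After finitely many applications of the claim we reach $(P_{0})$. The same holds with $Y$ and $Y'$ exchanged. The two resulting maps are inverse to each other, as one sees by choosing $x_{i}$ of very low level and using Definition \ref{coarse}(i). Thus, for all $\xi$ and $c$, we have an equivariant bijection
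\[
\iota:\pi_{0}K(\xi,c)\to\pi_{0}K'(\xi,c)
\]
which respects inclusions as $c$ increases.

\medskip\noindent\textbf{Step 2: the tubes correspond.}
Let $p$ be an axis of $Y$. By \eqref{distinct}, $\iota(S_{e})\neq\iota(S_{\nu e})$. Lemma \ref{principle} then provides an axis $p'$ of $Y'$ with $D'(p')=D(p)$ such that, for each $e\in E_{p}$, the component of $K'(\xi(e),\beta(e))$ containing $\iota(S_{e})$ contains a sheet of $p'$. This sheet is unique by Lemma \ref{forest}. Let $\varphi(e)\in E'_{p'}$ be its vector, so that $\xi(\varphi(e))=\xi(e)$.

The map $\varphi$ is continuous. Indeed, a path in $K'(\xi(e_{0}),\beta(e_{0}))$ from a point of $\iota(S_{e_{0}})$ to $\exp(2s\varphi(e_{0}))$ remains in $K'(\xi(e),\beta(e))$ for $e$ near $e_{0}$. Replacing $\nu$ by $\nu^{-1}$ does not change $p'$ or $\varphi$, so the construction is $\Gamma$-equivariant.

Consequently $\iota(S_{e})$ and $S'_{\varphi(e)}$ are two families of height $-s$ over $p$ in $Y'$. They lie in one component of $K'(\xi(e),\beta(e))$, which excludes the second alternative of Lemma \ref{principle}. Therefore
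\begin{equation}\label{match}
\iota(S_{e})=S'_{\varphi(e)}\qquad\text{for all }e\in E_{p}.
\end{equation}

Exchanging $Y$ and $Y'$ gives a map $\varphi'$ from $E'_{p'}$ to $E_{p''}$, for some axis $p''$ of $Y$ with $D(p'')=D(p)$. By \eqref{match} and its analogue, $S_{\varphi'\varphi(e)}=S_{e}$ for all $e\in E_{p}$. Lemma \ref{merge}(iv) gives $p''=p$, and \eqref{distinct} gives $\varphi'\varphi(e)=e$.

By symmetry, $p\mapsto p'$ is a bijection between the axes, and each $\varphi:E_{p}\to E'_{p'}$ is an isomorphism of coverings of $S_{\infty}-\partial D(p)$. The formula $\exp(te)\mapsto\exp(t\varphi(e))$ thus defines an equivariant family of homeomorphisms $\varphi:T_{p}\to T'_{p'}$ with $D'\circ\varphi=D$.

\medskip\noindent\textbf{Step 3: the merge levels for balls agree near the axes.}
Let $\A$ be the union of the axes of $Y$ and let $W=B_{Y}(\A,s)$. We show that
\begin{equation}\label{balls}
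m_{o}(x,y)=m'_{o}(\varphi(x),\varphi(y))\qquad\text{for all }x,y\in W\text{ and }o\in\HH^{n}.
\end{equation}

Let $x\in B_{Y}(p,s)$, $\xi\notin\partial D(p)$ and $c>b_{\xi}(x)$. Let $U$ be the component of $K(\xi,c)$ containing $x$. Since $c>b_{\xi}(p)-s$, the convex set $\{b_{\xi}<c\}\cap D(T_{p})$ contains the point at distance $2s$ from $D(p)$ on the perpendicular to $\xi$. Lift the segment from $D(x)$ to this point. We obtain a path in $U\cap T_{p}$ from $x$ to $\exp(2se)$, for some $e$ with $\xi(e)=\xi$. In particular $S_{e}\subset U$.

The image of this path under $\varphi$ lies in $K'(\xi,c)$ and joins $\varphi(x)$ to $S'_{\varphi(e)}$. By \eqref{match}, $S'_{\varphi(e)}\subset\iota(U)$. Hence $\varphi(x)\in\iota(U)$.

As $\iota$ is a bijection, $m_{\xi}(x,y)=m'_{\xi}(\varphi(x),\varphi(y))$ for all $\xi$ outside the boundaries of two subspaces. Lemma \ref{merge}(ii) extends this equality to every $\xi$, and Lemma \ref{merge}(iii) gives \eqref{balls}.

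\medskip\noindent\textbf{Step 4: construction of the isometry.}
Let $e$ be a unit normal vector to an axis of $Y$ and let $t>0$. Call the pair $(e,t)$ \emph{free} if the geodesic with initial vector $e$ reaches, at time $t$, a point $y=\exp(te)$ with $d_{Y}(y,\A)=t$.

The complement of $W$ is a complete Riemannian manifold with boundary, so its closed bounded sets are compact. It follows that every point of $Y-\A$ comes from a free pair. It also follows that, if $y_{j}\to y\notin\A$, then free pairs for the $y_{j}$ subconverge to a free pair for $y$.

Let $(e,t)$ be free, and put $y=\exp(te)$, $o=D(y)$ and $C=B_{\HH^{n}}(o,t)$. The ball $U=B_{Y}(y,t)$ meets no axis. It is therefore a component of $D^{-1}(C)$, mapped isometrically onto $C$. For $0<\tau<\min(s,t)$ it contains the point $x=\exp(\tau e)\in W$. Let $U'$ be the component of $D'^{-1}(C)$ containing $\varphi(x)$. By \eqref{balls},
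\begin{equation}\label{same}
w\in U\iff\varphi(w)\in U'\qquad\text{for every }w\in W.
\end{equation}

Taking $w\in\A$, we see that $U'$ meets no axis of $Y'$. By completeness $D':U'\to C$ is a covering, hence an isometry. Its centre $y'$ is reached by continuing the radial segment through $\varphi(x)$. So $(\varphi(e),t)$ is free and $y'=\exp(t\varphi(e))$.

If $(\bar e,t)$ is another free pair for $y$, then $\exp(\tau\bar e)\in U$. By \eqref{same}, $\exp(\tau\varphi(\bar e))\in U'$, and thus $\exp(t\varphi(\bar e))=y'$ as well.

We can therefore define $\Psi=\varphi$ on $\A$ and $\Psi(\exp(te))=\exp(t\varphi(e))$ for free pairs. This map is equivariant and satisfies $D'\circ\Psi=D$. It equals $\varphi$ on the tubes, and it is continuous elsewhere by the subconvergence of free pairs. The symmetric construction gives its inverse. Since $D$ and $D'$ preserve lengths of curves, so does the homeomorphism $\Psi$. Hence $\Psi$ is an isometry.\qed

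\begin{remark}
For $n=3$ the difference $b_{\xi}(Q)-b_{\xi}(P)$ is, up to a constant, the logarithm of the modulus of a rational function of $\xi$, so Lemma \ref{nomax} is the usual maximum principle. For $n=2$ the subspaces are points, and the difference always has a maximum on the circle at infinity. This is where the argument fails for surfaces.
\end{remark}

\section{Applications}

\subsection{Closed cone-manifolds}\label{closed}

Let $(M,\Sigma)$ be a closed hyperbolic cone-manifold, and let $N=M-\Sigma$. We recall why the ends of $N$ are $\pi_{1}$-injective; compare \cite{Koj}. On a tube $\{0<r\leq a\}$, replace the metric by
\[
dr^{2}+v_{1}(r)^{2}d\theta^{2}+v_{2}(r)^{2}g_{\HH^{n-2}},\qquad-\infty<r\leq a,
\]
where $v_{1}$ and $v_{2}$ are positive, increasing and convex, and agree with $\sinh$ and $\cosh$ near $a$. We obtain a complete metric of nonpositive curvature on $N$ in which the modified tubes are locally convex. They are therefore $\pi_{1}$-injective.

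Consequently the metric completion $Y$ of $\widetilde{N}$, for the original metric, is obtained by adding copies of $\HH^{n-2}$, around each of which the angle is infinite. It is simply connected, since loops can be pushed off these axes. With the extension of the developing map, $Y$ is a ramified space on which $\pi_{1}N$ acts with holonomy $\rho$.

\begin{lemma}\label{cocompact}
Let $\Gamma$ act on $Y$ and $Y'$ with the same holonomy. Suppose that both actions are properly discontinuous and cocompact on the complement of the open $s$-neighborhood of the axes. Then they are coarsely equivalent.
\end{lemma}

\begin{proof}
Denote these complements by $Y_{0}$ and $Y'_{0}$, with their length metrics. Choose $x_{1}\in Y_{0}$ and $x'_{1}\in Y'_{0}$. Take $I=\Gamma$, $x_{\gamma}=\gamma x_{1}$ and $x'_{\gamma}=\gamma x'_{1}$. The distance from $D(x_{\gamma})$ to $D'(x'_{\gamma})$ is a constant $L_{0}$, which gives condition (i) of Definition \ref{coarse}.

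Every point of $Y_{0}$ is within some fixed distance $\delta$ of the orbit. Given a point of $K(\xi,c)$, lift a long segment directed towards $\xi$, and then go to an orbit point by a path of length at most $\delta+s$. This gives (ii).

Let a path of $K(\xi,c)$ join $x_{\gamma}$ to $x_{\gamma'}$. Perturb it off the axes and push it radially into $Y_{0}$, which raises its level by at most $s$. Subdividing it, we find elements $\gamma=\gamma_{0},\ldots,\gamma_{k}=\gamma'$ such that $b_{\xi}(x_{\gamma_{j}})<c+s+\delta$ and consecutive orbit points are within distance $2\delta+1$ in $Y_{0}$. The elements $\gamma_{j}^{-1}\gamma_{j+1}$ then lie in a fixed finite set. So consecutive points $x'_{\gamma_{j}}$ are joined by paths of length at most a fixed $L_{1}$. Their union lies in $K'(\xi,c+s+\delta+L_{0}+L_{1})$, which gives (iii). The symmetric conditions are proved in the same way.
\end{proof}

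\begin{proof}[Proof of Theorem \ref{main}]
Let $Y$ and $Y'$ be the completed universal covers of the regular parts. The group $\Gamma=\pi_{1}(M-\Sigma)$ acts on $Y$, and on $Y'$ through $\vartheta$. After composing $D'$ with an isometry of $\HH^{n}$, the two holonomies are equal. Lemma \ref{cocompact} and Theorem \ref{rigid} give an equivariant isometry $Y\to Y'$ which matches the axes. It descends to an isometry $M-\Sigma\to M'-\Sigma'$ inducing $\vartheta$, and this isometry extends to the completions.
\end{proof}

\begin{proof}[Proof of Theorem \ref{branched} and Corollary \ref{covers}]
For a branched hyperbolic manifold the developing map is defined on $\widetilde{M}$. Each component $p$ of the preimage of $\Sigma$ is complete and is mapped by a local isometry into a subspace, hence isometrically onto it. So $\widetilde{M}$ is a ramified space, where $2\pi k_{p}$ is the cone angle along $p$. The group $\pi_{1}M$ acts on it properly discontinuously and cocompactly. Lemma \ref{cocompact} and Theorem \ref{rigid} give Theorem \ref{branched}.

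In the corollary, lift $F$ and $F'$ to developing maps which are equivariant for $F_{*}=F'_{*}\circ h_{*}$. The isometry of Theorem \ref{rigid} commutes with them, so it descends to a homeomorphism $\Psi$ with $F'\circ\Psi=F$ and $\Psi_{*}=h_{*}$. The manifold $M'$ is locally CAT$(-1)$, since its cone angles exceed $2\pi$. It is thus aspherical, and $\Psi\simeq h$.
\end{proof}

\subsection{Dehn surgery space}\label{dehn}

Let $N$ be the interior of a compact orientable $3$-manifold $\overline{N}$ with torus boundary. A hyperbolic metric on $N$ defines a point of $\DS(N)$ if each boundary torus has a collar, whose lines are the radial geodesics, on which the metric is of one of two kinds:
\begin{itemize}
\item a rank two cusp;
\item the quotient of $(0,a)\times\mathbb{R}^{2}$, with the metric $dr^{2}+\sinh^{2}r\,d\theta^{2}+\cosh^{2}r\,dz^{2}$, by a lattice of translations in $(\theta,z)$.
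\end{itemize}
In the second case the end is a \emph{singularity of Dehn surgery type}; see \cite{Thu,HK3}. Structures converge in $\DS(N)$ when, after isotopies, their metrics converge smoothly on compact sets. We use two known facts.

\begin{enumerate}
\item[(A)] If $\DS(N)\neq\emptyset$, then $N$ admits a complete hyperbolic metric of finite volume \cite[Lemma 3.8]{HK2}. In particular $\overline{N}$ is Haken, has incompressible boundary, and is not an $I$-bundle.
\item[(B)] The map $\hol$ is continuous. If representations $\rho_{i}$ converge to the holonomy of $g\in\DS(N)$, then for large $i$ they are holonomies of structures $g_{i}\in\DS(N)$ converging to $g$. The complex lengths of the peripheral elements converge up to sign, to zero at the cusps of $g$. See \cite[Chapter 5]{Thu} and \cite[Chapter 5]{CHK}.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{embedding}]
The holonomy of a structure in $\DS(N)$ fixes no point $\xi$ at infinity. Otherwise the gradient of $b_{\xi}\circ D$ would descend to a unit vector field on $N$ of divergence $2$. This contradicts the divergence theorem, because the ends have cross-sections of arbitrarily small area. So the holonomies are irreducible. Near them, $X(N)$ is the space of conjugacy classes of representations \cite{HP}.

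Let $g,g'\in\DS(N)$ have the same character. Choose developing maps $D$ and $D'$ with the same holonomy. By (A), the completions $Y$ and $Y'$ of $\widetilde{N}$ are ramified spaces, with one axis for each lift of a singular end. The stabilizer of an axis $p$ acts as a lattice on $E_{p}=\mathbb{R}^{2}$.

The peripheral holonomy is parabolic at a cusp and contains a loxodromic element at a singular end. Hence $g$ and $g'$ have the same cusps. By uniqueness of collars, we may change $g'$ by an isotopy so that the two collars coincide near $\partial\overline{N}$, with the same arclength parameter on the radial rays of the cusps.

The function $d(D(y),D'(y))$ on $\widetilde{N}$ is invariant under $\pi_{1}N$. We claim that it is bounded. It suffices to consider the part of a lifted collar lying over a compact fundamental domain of the torus. At a singular end, both $D$ and $D'$ map this part to a bounded set. At a cusp, both map the radial rays to unit speed rays which start in a compact set and end at the same parabolic fixed point. The claim follows.

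Take $I=\widetilde{N}$, with its inclusions in $Y$ and $Y'$. Condition (i) of Definition \ref{coarse} is the claim. Condition (ii) follows by lifting rays directed towards $\xi$. Condition (iii) follows from (i), because paths in $K(\xi,c)$ can be perturbed off the axes.

Theorem \ref{rigid} now gives an isometry $(N,g)\to(N,g')$ which induces the identity on $\pi_{1}N$. By (A) and Waldhausen's theorem \cite[Theorem 7.1]{Wal}, it is isotopic to the identity. So $\hol$ is injective. By (B), its image is open and its inverse is continuous.
\end{proof}

\begin{proof}[Proof of Corollary \ref{sequences}]
After conjugation, the holonomies of $M_{i}$ converge to that of $g$. Let $g_{i}$ be the structures given by (B). By Theorem \ref{embedding}, $g_{i}$ is isotopic to $M_{i}$ for large $i$. Hence $M_{i}$ converges to $g$. The cone angles and the singular lengths are read from the complex lengths of meridians and longitudes, so they converge too.
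\end{proof}

\subsection{Small links}\label{small}

As in \cite{Bar2}, a link $\Sigma\subset M$ is \emph{small} if its exterior contains no essential surface which is closed or bounded by meridians.

\begin{proof}[Proof of Corollary \ref{finite}]
Let $N=M-\Sigma$, and let $\mu_{1},\ldots,\mu_{l}$ be the meridians. Consider the regular map
\[
\Theta=(\operatorname{tr}^{2}\mu_{1},\ldots,\operatorname{tr}^{2}\mu_{l}):X(N)\to\mathbb{C}^{l}.
\]
If a fibre of $\Theta$ were infinite, it would contain an algebraic curve. By Culler--Shalen theory \cite{CS}, in its $PSL_{2}(\mathbb{C})$ form \cite{BZ}, an ideal point of this curve gives a nontrivial action of $\pi_{1}N$ on a tree in which every meridian fixes a vertex. Such an action yields an essential surface which is closed or bounded by meridians, contrary to the hypothesis.

All the fibres of $\Theta$ are therefore finite. They are defined by equations of bounded degree, so B\'ezout's theorem bounds their cardinality by a constant $C(M,\Sigma)$. The cone structures with angles $\alpha$ have their characters in the fibre over $(4\cos^{2}(\alpha_{j}/2))_{j}$, and by Theorem \ref{embedding} distinct structures have distinct characters.
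\end{proof}

\begin{thebibliography}{MBW}

\bibitem[Bar1]{Bar1} A. P. Barreto, \emph{Deformations of hyperbolic cone-structures: study of the collapsing case}, arXiv:1201.2923.

\bibitem[Bar2]{Bar2} A. P. Barreto, \emph{Deformation of hyperbolic cone-structures: study of the non-collapsing case}, arXiv:1203.1591.

\bibitem[BZ]{BZ} S. Boyer and X. Zhang, \emph{On Culler--Shalen seminorms and Dehn filling}, Ann. of Math. 148 (1998).

\bibitem[CHK]{CHK} D. Cooper, C. Hodgson and S. Kerckhoff, \emph{Three-dimensional orbifolds and cone-manifolds}, MSJ Memoirs 5, 2000.

\bibitem[CS]{CS} M. Culler and P. Shalen, \emph{Varieties of group representations and splittings of $3$-manifolds}, Ann. of Math. 117 (1983).

\bibitem[Dow]{Dow} J. Dowty, \emph{A new invariant on hyperbolic Dehn surgery space}, Algebr. Geom. Topol. 2 (2002), 465--497.

\bibitem[FPS]{FPS} D. Futer, J. Purcell and S. Schleimer, \emph{Hyperbolic manifolds without positive spun triangulations}, arXiv:2607.08473.

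\bibitem[GT]{GT} M. Gromov and W. Thurston, \emph{Pinching constants for hyperbolic manifolds}, Invent. Math. 89 (1987).

\bibitem[HP]{HP} M. Heusener and J. Porti, \emph{The variety of characters in $PSL_{2}(\mathbb{C})$}, Bol. Soc. Mat. Mexicana 10 (2004).

\bibitem[HK1]{HK1} C. Hodgson and S. Kerckhoff, \emph{Rigidity of hyperbolic cone-manifolds and hyperbolic Dehn surgery}, J. Differential Geom. 48 (1998).

\bibitem[HK2]{HK2} C. Hodgson and S. Kerckhoff, \emph{Universal bounds for hyperbolic Dehn surgery}, Ann. of Math. 162 (2005).

\bibitem[HK3]{HK3} C. Hodgson and S. Kerckhoff, \emph{The shape of hyperbolic Dehn surgery space}, Geom. Topol. 12 (2008).

\bibitem[Izm]{Izm} I. Izmestiev, \emph{Examples of infinitesimally flexible $3$-dimensional hyperbolic cone-manifolds}, arXiv:0910.2876.

\bibitem[Koj]{Koj} S. Kojima, \emph{Deformations of hyperbolic $3$-cone-manifolds}, J. Differential Geom. 49 (1998).

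\bibitem[Mon]{Mon} G. Mondello, \emph{Poisson structures on the Teichm\"uller space of hyperbolic surfaces with conical points}, arXiv:0812.1602.

\bibitem[MBW]{MBW} D. Morozov, K. Beketayev and G. Weber, \emph{Interleaving distance between merge trees}, TopoInVis, 2013.

\bibitem[PP]{PP} D. Panov and A. Petrunin, \emph{Ramification conjecture}, arXiv:1312.6856.

\bibitem[Tan]{Tan} S. P. Tan, \emph{Branched $\mathbb{CP}^{1}$-structures on surfaces with prescribed real holonomy}, Math. Ann. 300 (1994).

\bibitem[Thu]{Thu} W. Thurston, \emph{The geometry and topology of three-manifolds}, Princeton lecture notes, 1979.

\bibitem[Wal]{Wal} F. Waldhausen, \emph{On irreducible $3$-manifolds which are sufficiently large}, Ann. of Math. 87 (1968).

\bibitem[Yos1]{Yos1} K. Yoshida, \emph{Degeneration of $3$-dimensional hyperbolic cone structures with decreasing cone angles}, arXiv:1909.06622.

\bibitem[Yos2]{Yos2} K. Yoshida, \emph{Holed cone structures on $3$-manifolds}, arXiv:2210.14765.

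\end{thebibliography}
\end{document}
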